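\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dW}{d_{\mathrm{Wat}}}
\newcommand{\dS}{\operatorname{dist}_{\mathbb S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{The optimal rate of reconstruction in the mating of trees\\ is given by Watabiki's formula}
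\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Duplantier, Miller, and Sheffield, a $\gamma$-Liouville quantum gravity (LQG) surface decorated by space-filling SLE is a measurable function of a planar Brownian motion. We find the sharp quantitative form of this theorem for every $\gamma\in(0,2)$. Suppose that the curve is cut into cells of LQG area $\ep$ and that one observes the four boundary lengths of each cell. Then the best possible error in recovering the relative position of three marked points of the curve is, up to constants, $\ep^{1/\dW}$, where
\[
\dW=1+\frac{\gamma^2}{4}+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2}.
\]
In particular, no embedding of the mated-CRT map converges to LQG at a faster rate. The number $\dW$ is Watabiki's prediction for the Hausdorff dimension of LQG, which is known to be false for small $\gamma$. Our result identifies a quantity for which the formula is exact for all $\gamma\in(0,2)$.
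\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The mating of trees theorem of Duplantier, Miller, and Sheffield~\cite{DMS} encodes a $\gamma$-Liouville quantum gravity (LQG) surface, together with an independent space-filling Schramm--Loewner evolution (SLE) on it, by a planar Brownian motion $Z$. The topology of the surface can be read off from $Z$ directly. Its conformal structure is also determined by $Z$, but this is much less evident, and it is the part of the theorem which connects conformal embeddings of random planar maps to LQG.

Discretizing $Z$ at mesh $\ep$ produces the \emph{mated-CRT map}. The Tutte embedding~\cite{GMS} and the Smith embedding~\cite{BGS} of this map converge to LQG as $\ep\to0$; see also~\cite{Hol,HY} for embeddings of tree-weighted maps. These results lead to the question of how much of the conformal structure is actually contained in the discretization. That is, what is the fastest rate of convergence that any reconstruction procedure can have? The argument of~\cite[Section 9]{DMS} shows that the best possible error tends to zero, without identifying its order. To our knowledge the order was not previously known for any value of $\gamma$.

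We answer this question, up to multiplicative constants, for all $\gamma\in(0,2)$. The answer is expressed in terms of
\begin{equation}\label{eq-wat}
\dW:=1+\frac{\gamma^2}{4}+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2}.
\end{equation}
Watabiki~\cite{Wat} proposed~\eqref{eq-wat} as the Hausdorff dimension of $\gamma$-LQG. It gives the correct value $4$ at $\gamma=\sqrt{8/3}$, but it is false for small $\gamma$ by work of Ding and Goswami~\cite{DGo}; see~\cite{DGw,BB} for further discussion. Watabiki's derivation (reviewed in~\cite{AB}) applies the KPZ relation to a functional which scales like the inverse of the metric tensor, and then assumes that this functional measures geodesic distances. In our problem a functional with the same scaling appears, namely the sum of the fourth powers of the Euclidean diameters of the cells. No distances are involved, and we make no claim about the Hausdorff dimension.

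\subsection{Main results}\label{sec-results}

Fix $\gamma\in(0,2)$. Let $(\C,h,0,\infty)$ be a $\gamma$-quantum cone, with area measure $\mu$. Let $\eta:\R\to\C$ be a whole-plane space-filling SLE$_{16/\gamma^2}$ from $\infty$ to $\infty$, sampled independently of $h$ and then parameterized by $\mu$-mass so that $\eta(0)=0$. Let $Z=(L,R)$ be its left/right boundary length process. These objects are reviewed in Section~\ref{sec-prelim}.

For an interval $I=[u,v]$, set
\[
Y(I):=\Big(L_v-L_u,\ \min_I L-L_u,\ R_v-R_u,\ \min_I R-R_u\Big).
\]
Knowing $Y(I)$ is equivalent to knowing the LQG lengths of the four boundary arcs of the \emph{cell} $\eta(I)$. For $\ep>0$ let
\[
I_k:=[k\ep,(k+1)\ep],\qquad \F_\ep:=\sigma\big(Y(I_k):k\in\Z\big).
\]
The process $Z$ determines $\eta$ only up to a complex affine map, so the simplest quantity one can try to recover is the shape of a triangle. Fix distinct $t_0,t_1,t_2\in\R$ and define
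\begin{equation}\label{eq-X}
z_i:=\eta(t_i),\qquad X:=\frac{z_2-z_0}{z_1-z_0}.
\end{equation}
Let $\dS$ be the chordal distance on the Riemann sphere.

\begin{thm}[Optimal rate of reconstruction]\label{thm-main}
There are constants $p>2$ and $c,C,\ep_*>0$, depending only on $\gamma,t_0,t_1,t_2$, such that the following holds for each $\ep\in(0,\ep_*)$.
\begin{enumerate}
\item (Upper bound) There is an $\F_\ep$-measurable random variable $X_\ep$ with
\[
\E\big[\dS(X,X_\ep)^p\big]^{1/p}\le C\ep^{1/\dW}.
\]
\item (Lower bound) Every $\F_\ep$-measurable random variable $X_\ep$ satisfies
\[
\PP\big[\dS(X,X_\ep)\ge c\,\ep^{1/\dW}\big]\ge c .
\]
\end{enumerate}
\end{thm}

For example, the rate is $\ep^{1/4}$ for $\gamma=\sqrt{8/3}$ and $\ep^{2/(3+\sqrt{17})}$ for $\gamma=\sqrt2$.

The mated-CRT map $\mathcal G^\ep$ has vertex set $\Z$. Two vertices $j<k$ are adjacent if
\[
\max\Big(\min_{I_j}L,\ \min_{I_k}L\Big)\le\min_{[(j+1)\ep,\,k\ep]}L
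\]
or if the same holds for $R$. This graph and its planar structure are $\F_\ep$-measurable, so the lower bound has the following immediate consequence.

\begin{cor}[No embedding converges faster]
For each $n$, let $\Psi_n:\Z\to\C$ be any function determined by the vertex-labeled planar map $\mathcal G^{1/n}$, with $\Psi_n(n)\ne\Psi_n(0)$. There is $c=c(\gamma)>0$ such that for all large $n$,
\[
\PP\left[\dS\left(\frac{\Psi_n(2n)-\Psi_n(0)}{\Psi_n(n)-\Psi_n(0)},\ \frac{\eta(2)}{\eta(1)}\right)\ge c\,n^{-1/\dW}\right]\ge c .
\]
\end{cor}

The estimator in the upper bound is obtained from a conditional expectation, and it uses the boundary lengths as well as the graph. We do not prove that any of the classical embeddings attains the optimal rate.

\subsection{Outline}

Section~\ref{sec-prelim} lists the results from the literature which we use. In Section~\ref{sec-swap} we resample $Z$ on one interval $I$ conditionally on $Y(I)$. This moves the rest of the surface by a conformal map $z\mapsto z+b_1/(z-w)+\cdots$, where $w$ is a point of the cell and $|b_1|\le(\diam\eta(I))^2$. This operation, and its combination with the Efron--Stein inequality, are due to~\cite[Section 9]{DMS}; a related replacement argument appears in~\cite{GM}.

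In Section~\ref{sec-upper} we prove the upper bound. The main task is an up-to-constants moment estimate for a weighted sum of the fourth powers of the cell diameters, which we obtain by comparison with a Gaussian multiplicative chaos of negative parameter.

The lower bound has two further ingredients. First, we need to know that $b_1$ does not vanish identically. This is shown in Section~\ref{sec-dipole}, by using the resampling of a very small cell to probe the effect of resampling a large one. Second, we need to rule out cancellations between the effects of different cells. This is done in Section~\ref{sec-lower}, using a second-order distortion estimate for pairs of cells and an integration by parts.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $a\preceq b$ if $a\le Cb$ for a constant $C$ which does not depend on $\ep$ or on the other varying quantities, and $a\asymp b$ if $a\preceq b\preceq a$. The open Euclidean ball is $B(z,s)$, and $\D=B(0,1)$. A \emph{dyadic} number is an integer power of $2$. We set
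\[
Q:=\frac2\gamma+\frac\gamma2,\qquad \lambda:=\frac{2}{\dW}\in(0,1),\qquad \xi(\theta):=\frac{\gamma^2\theta^2}{2}+\gamma(Q-\gamma)\theta .
\]
The formula~\eqref{eq-wat} enters the proof only through the equivalent identities
\begin{equation}\label{eq-lambda}
\frac{\gamma^2\lambda^2}{2}+\gamma Q\lambda=2,\qquad \xi(\lambda)=2-\gamma^2\lambda,\qquad \xi(1+\lambda)=4 .
\end{equation}
We will use the following elementary Green's function bound. If $(W_n)$ is a Gaussian random walk with non-zero drift and $\psi\ge0$, then
\begin{equation}\label{eq-green}
\sum_{n\ge1}\E[\psi(W_n)\mid W_0]\preceq\int_\R\psi(y)\,dy .
\end{equation}

\subsection{Liouville quantum gravity}\label{sec-lqg}

Let $h^0$ be a whole-plane Gaussian free field with average zero on $\partial\D$. Its covariance in $\D$ is $-\log|z-w|$. Write $h^0_s(w)$ for its average on $\partial B(w,s)$. As long as $B(w,s)\subset\D$, this is a standard Brownian motion in the variable $\log(1/s)$. Moreover,
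\begin{equation}\label{eq-zoom}
\big(h^0(w+s\,\cdot)-h^0_s(w)\big)\big|_\D\ \text{ has the law of $h^0|_\D$ and is independent of $h^0_s(w)$.}
\end{equation}

For $|\alpha|<2$ and a field $g$, let $\mu^\alpha_g=\lim_{s\to0}s^{\alpha^2/2}e^{\alpha g_s(z)}\,dz$ be the associated Gaussian multiplicative chaos. We use the following standard facts~\cite{DS,RV}. If $U$ is a non-empty open set with closure in $\D$, then $\mu^\alpha_{h^0}(U)$ has finite moments of all orders in $(-\infty,4/\alpha^2)$. By~\eqref{eq-zoom}, each negative moment of the mass of a ball in $B(0,3/4)$ is bounded by a constant times a power of its radius. Finally, for non-negative functionals $\Lambda$ of the field in $\D$ and a point,
\begin{equation}\label{eq-rooted}
\E\int_U\Lambda(h^0,w)\,\mu^\alpha_{h^0}(dw)=\int_U\E\big[\Lambda(h^0-\alpha\log|\cdot-w|,\,w)\big]\,dw .
\end{equation}

We take the $\gamma$-quantum cone in its circle average embedding~\cite[Section 4.3]{DMS}, and $\mu=\mu^\gamma_h$. Then $h|_\D$ has the law of $(h^0-\gamma\log|\cdot|)|_\D$. The process
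\[
S_t:=\gamma\big(h_{e^{-t}}(0)-Qt\big),\qquad t\ge0,
\]
is a Brownian motion started from $0$ with variance $\gamma^2$ and drift $-\gamma(Q-\gamma)<0$, so that $\E[e^{-\theta S_t}]=e^{\xi(\theta)t}$. It is independent of the circle averages of radius larger than $1$ and of the non-radial part of $h$.

For $x\in(0,1)$ let
\begin{equation}\label{eq-rescale}
\tau_x:=\inf\{t\ge0:S_t=\log x\},\qquad h^x:=h(e^{-\tau_x}\cdot)-Q\tau_x-\gamma^{-1}\log x,\qquad \eta^x:=e^{\tau_x}\eta(x\,\cdot).
\end{equation}
Then $(h^x,\eta^x)$ has the law of $(h,\eta)$~\cite[Proposition 4.13]{DMS}. By the strong Markov property, the pair consisting of $h^x|_\D$ and the unparameterized curve $\eta^x$ is independent of $(S_t)_{t\le\tau_x}$.

\subsection{Space-filling SLE and the mating of trees}\label{sec-mot}

Let $\kappa=16/\gamma^2$. The curve $\eta$ is continuous and surjective, and $\eta(t)\to\infty$ as $|t|\to\infty$. Its law modulo parameterization is invariant under translations and dilations~\cite{IG4,DMS}. Since $\mu$ charges every open set, segments of $\eta$ with non-overlapping time intervals have disjoint interiors. We rely on the following results.

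\begin{itemize}
\item[(M1)] (Encoding~\cite[Theorems 1.9 and 1.11]{DMS}, \cite{GHMS}.) The process $Z$ is a two-sided planar Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. It a.s.\ determines $\eta$ up to a complex affine map. Translating time, or applying Brownian scaling to $Z$, corresponds to making the same affine time change in $\eta$.

\item[(M2)] (Topology~\cite[Sections 1.3, 1.4, and 8]{DMS}.) Call $s<t$ \emph{linked} if $L_s=L_t=\min_{[s,t]}L$ or $R_s=R_t=\min_{[s,t]}R$, and let $\sim$ be the equivalence relation generated by the links. Almost surely, $\eta(s)=\eta(t)$ if and only if $s\sim t$. In particular, a fixed time is a.s.\ equivalent to no other time.

\item[(M3)] (Locality~\cite{DMS}, \cite[Lemma 3.12]{GHS}.) For a closed, possibly unbounded, interval $J$, the increments of $Z$ on $J$ a.s.\ determine the curve-decorated quantum surface parameterized by $\inte\eta(J)$. Thus, in any coupling of two copies $Z,Z'$, a.s.\ on the event that their increments agree on $J$, the rule $\eta(t)\mapsto\eta'(t)$ defines a conformal map $\inte\eta(J)\to\inte\eta'(J)$.

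\item[(M4)] (Removability~\cite[Proposition 3.16]{DMS}, based on~\cite{JS,RS}.) For fixed $u$, the boundary of $\eta((-\infty,u])$ is the union of two whole-plane SLE$_{\gamma^2}(2-\gamma^2)$ curves. Almost surely, a homeomorphism between open subsets of $\C$ which is conformal off these curves is conformal.

\item[(M5)] (Roundness~\cite[Proposition 3.4 and Remark 3.9]{GHM}; see also~\cite[Lemma 4.3]{GM}.) The infimum of the numbers $M\ge1$ such that each segment of $\eta$ in $\D$ of diameter at least $1/4$ contains a ball of radius $1/M$ has finite moments of all orders.
\end{itemize}

The remaining facts are used only in Lemma~\ref{lem-not-id}. If $\kappa\ge8$, then each cell is a.s.\ a closed Jordan domain. If $\kappa\in(4,8)$, call $[\sigma,\sigma']$ a \emph{cone interval} if $L\ge L_{\sigma'}$ and $R\ge R_{\sigma'}$ on it and $\sigma$ is minimal with this property. The following is derived from~\cite{DMS} in~\cite[Lemma 3.1, Proposition 3.9, Lemma 3.16, and Section 6.2]{GM}.

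\begin{itemize}
\item[(M6)] (Bubbles.) Let $\kappa\in(4,8)$. Skipping the cone intervals contained in $[0,\infty)$ turns $\eta|_{[0,\infty)}$ into a chordal SLE$_\kappa$ in each component of $\inte\eta([0,\infty))$. The closures of the regions cut out by these curves are the images of the maximal cone intervals in $[0,\infty)$. Furthermore, fix $0<t<T$ and let $[\sigma,\sigma']$ be the maximal cone interval in $[0,T]$ which contains $t$. Given $\sigma$, $\sigma'$, and $Z$ outside $(\sigma,\sigma')$, the surface parameterized by $\eta([\sigma,\sigma'])$ and marked at $\eta(\sigma)$ is a quantum disk of given area and perimeter, marked at a point sampled uniformly from its boundary length measure.
\end{itemize}

\section{Resampling a single cell}\label{sec-swap}

In this section we describe how the curve changes when $Z$ is modified on one interval, and we bound the resulting change in $X$.

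\subsection{The swapping map}

\begin{defn}
Let $I=[u,v]$. Two copies $Z,Z'$ of the Brownian motion \emph{match across $I$} if they have the same increments on $(-\infty,u]$ and on $[v,\infty)$ and the same value of $Y(I)$. We say that $Z'$ is obtained by \emph{resampling $I$} if, in addition, $Z$ and $Z'$ are conditionally independent given these data.
\end{defn}

Let $\eta'$ be the curve associated with $Z'$. Let $K$ be the \emph{hull} of $\eta(I)$, i.e., the complement of the unbounded component of $\C\setminus\eta(I)$, and let $K'$ be the hull of $\eta'(I)$.

\begin{lem}\label{lem-swap}
In any coupling, a.s.\ on the event that $Z$ and $Z'$ match across $I$, the following holds. We have $\eta(t)\in\eta(I)$ if and only if $\eta'(t)\in\eta'(I)$. The rule $f(\eta(t))=\eta'(t)$ defines a conformal map $f:\C\setminus\eta(I)\to\C\setminus\eta'(I)$, which takes $\C\setminus K$ onto $\C\setminus K'$.
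\end{lem}

\begin{proof}
Two times outside $I$ are linked for $Z$ exactly when they are linked for $Z'$. A time $s<u$ is linked through $L$ to some time in $I$ exactly when $L_s=\min_{[s,u]}L\ge\min_IL$. This condition is the same for $Z$ and $Z'$, and similarly for $R$ and for $s>v$. Hence the set $\mathcal T$ of times whose equivalence class avoids $I$, and the restriction of $\sim$ to $\mathcal T$, are the same for $Z$ and $Z'$.

By (M2), $f$ is a well-defined bijection. Both curves are proper, hence quotient maps, so $f$ is a homeomorphism, and $f(z)\to\infty$ as $z\to\infty$. By (M3), $f$ is conformal on $\inte\eta((-\infty,u])$ and on $\inte\eta([v,\infty))$. The rest of its domain lies in $\partial\eta((-\infty,u])$, so we conclude by (M4).
\end{proof}

We call $f$ the \emph{swapping map}. We always choose the affine normalization of $\eta'$ so that $f(z)=z+O(1/z)$ at $\infty$; thus $\eta'(0)$ need not be $0$. Let $w=\eta(u)$ and $d=\diam\eta(I)$. By the area theorem,
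\begin{equation}\label{eq-laurent}
f(z)=z+\sum_{n\ge1}\frac{b_n}{(z-w)^n}\quad\text{for }|z-w|>d,\qquad |b_n|\le d^{n+1}.
\end{equation}
Consequently, for $|z-w|\ge2d$,
\begin{equation}\label{eq-distort}
|f(z)-z|\le\frac{2d^2}{|z-w|},\qquad|f'(z)-1|\le\frac{4d^2}{|z-w|^2},\qquad|f''(z)|\le\frac{16d^2}{|z-w|^3}.
\end{equation}
By the Koebe quarter theorem, the complement of $f(\{|z-w|>2d\})$ lies in $\overline{B(w,4d)}$. So $|\eta(t)-w|\le2d$ implies $|\eta'(t)-w|\le4d$. Together with~\eqref{eq-distort}, this gives
\begin{equation}\label{eq-move}
|\eta'(t)-\eta(t)|\preceq\frac{d^2}{d+|\eta(t)-w|}\qquad\text{for all }t\in\R .
\end{equation}

The next lemma says that $f$ does not depend on the field far from the cell.

\begin{lem}\label{lem-local}
Let $I\subset J$ be compact intervals and let $Z'$ be obtained by resampling $I$. On the event $\{K\subset\inte\eta(J)\}$, the map $f|_{\C\setminus K}$ and the curve $\eta'|_J$ are a.s.\ determined by $\eta|_J$ and the increments of $Z$ and $Z'$ on $J$.
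\end{lem}

\begin{proof}
Take a second sample, denoted with tildes, which is conditionally independent of the first given the stated data. On our event, $\eta(t)\notin K$ for every $t\notin\inte J$. The same then holds for $\eta'$ and $K'$, so $K'\subset\inte\eta'(J)$.

By (M3), the map $\eta'(t)\mapsto\wt\eta'(t)$ is conformal on $\inte\eta'(J)$. The map $\wt f\circ f^{-1}$ is conformal on $\C\setminus K'$. These two maps agree on the intersection of their domains, since $\eta|_J=\wt\eta|_J$. They therefore define an entire function of the form $z+O(1/z)$, which must be the identity.
\end{proof}

\subsection{The influence of a cell}

Let $F$ be the image of $X$ in the unit sphere of $\R^3$ under stereographic projection. Then $F=\Phi(\mathbf z)$, where $\mathbf z=(z_1-z_0,z_2-z_0)$ and $\Phi$ is smooth on $\C^2\setminus\{0\}$ and invariant under complex scaling. The chordal distance is
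\begin{equation}\label{eq-chordal}
|\Phi(\mathbf z)-\Phi(\mathbf z')|=\frac{2|\det(\mathbf z,\mathbf z')|}{|\mathbf z|\,|\mathbf z'|}\le\frac{2|\mathbf z-\mathbf z'|}{|\mathbf z|}.
\end{equation}
Let $r:=\diam\{z_0,z_1,z_2\}\asymp|\mathbf z|$. For $k\in\Z$ define
\[
w_k:=\eta(k\ep),\qquad d_k:=\diam\eta(I_k),\qquad\delta_k:=\dist\big(\eta(I_k),\{z_0,z_1,z_2\}\big),
\]
and
\begin{equation}\label{eq-Delta}
\rho_k:=\max\{\delta_k,\min\{d_k,r\}\},\qquad s_k:=\min\{d_k,\rho_k\},\qquad
\Delta_k:=\Big(\frac{s_k}{\rho_k}\Big)^2\min\Big\{\frac{\rho_k}{r},\frac r{\rho_k}\Big\}.
\end{equation}

\begin{lem}\label{lem-influence}
If $F'$ is the value of $F$ after resampling $I_k$, then a.s.\ $|F-F'|\preceq\Delta_k$.
\end{lem}

\begin{proof}
If $\delta_k<10r$, then~\eqref{eq-move} and~\eqref{eq-chordal} give
\[
|F-F'|\preceq\min\Big\{1,\frac{d_k^2}{r(d_k+\delta_k)}\Big\}\preceq\Delta_k.
\]
Now suppose $\delta_k\ge10r$, so that $\Delta_k=(r/\delta_k)\min\{1,d_k/\delta_k\}^2$. The swapping map is univalent on $B(z_0,\delta_k)$, even when this ball lies in a bounded component of $\C\setminus\eta(I_k)$. By the Koebe distortion theorem, $|f''/f'|\preceq1/\delta_k$ on $B(z_0,r)$. If $d_k\le\delta_k/10$, then~\eqref{eq-distort} improves this to $d_k^2/\delta_k^3$. Since $F$ is invariant under affine maps, $|F-F'|\preceq r\sup_{B(z_0,r)}|f''/f'|\preceq\Delta_k$.
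\end{proof}

\section{The upper bound}\label{sec-upper}

The goal of this section is the following estimate, which is also needed for the lower bound.

\begin{prop}\label{prop-moment}
There exists $q=q(\gamma)>1$ such that $\E\big[\big(\sum_{k\in\Z}\Delta_k^2\big)^q\big]\preceq\ep^{\lambda q}$.
\end{prop}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm-main}, assuming Proposition~\ref{prop-moment}]
Given $\F_\ep$, the increments of $Z$ on the intervals $I_k$ are independent, and $F$ is a function of them. The $L^p$ form of the Efron--Stein inequality~\cite[Theorem 2]{BBLM} states that for $p\ge2$ and a bounded function $G$ of independent variables,
\[
\E|G-\E G|^p\le C_p\,\E\Big[\Big(\sum_k|G-G^{(k)}|^2\Big)^{p/2}\Big],
\]
where $G^{(k)}$ is obtained by resampling the $k$th variable. It extends from finitely many to countably many variables by martingale convergence. We apply it conditionally on $\F_\ep$ to the coordinates of $F$, with $p=2q$. By Lemma~\ref{lem-influence},
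\begin{equation}\label{eq-upper}
\E\big[|F-\E[F\mid\F_\ep]|^{2q}\big]\preceq\ep^{\lambda q}.
\end{equation}
Let $X_\ep$ correspond to a point of the unit sphere closest to $\E[F\mid\F_\ep]$. Then $\dS(X,X_\ep)\le2|F-\E[F\mid\F_\ep]|$. Since $\lambda/2=1/\dW$, the claim follows.
\end{proof}

\subsection{Counting crossings of small mass}

For $z\in\C$ and $s,x>0$, let $N_x(z,s)$ be the largest number of time intervals, with disjoint interiors and each of length at most $x$, whose images under $\eta$ meet both $\overline{B(z,s)}$ and $\partial B(z,2s)$. For dyadic $\rho$ set
\begin{equation}\label{eq-V}
V_\rho(x):=\rho^{-4}\sum_{\text{dyadic }s\le\rho/64}s^2\int_{\{\rho/2<|z|<3\rho\}}N_x(z,s)\,dz .
\end{equation}
This quantity is non-decreasing in $x$, and it depends only on the unparameterized curve and on $\mu|_{B(0,4\rho)}$. If $\mu$ is replaced by a measure which is at least $c\mu$, then the new value of $V_\rho(x)$ is at most the old value of $V_\rho(x/c)$.

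\begin{lem}\label{lem-V}
If $q>1$ is sufficiently close to $1$, then for all $x>0$ and all dyadic $\rho\le1/4$,
\[
\E[V_\rho(x)^q]\preceq x^{\lambda q}\rho^{-\xi(\lambda q)} .
\]
\end{lem}

\begin{proof}
By~\eqref{eq-zoom}, $V_\rho(x)$ has the law of $V_{1/4}(xe^{-S})$, where $S$ is an independent copy of $S_{\log(1/(4\rho))}$. Since $\E[e^{-\lambda qS}]=(4\rho)^{-\xi(\lambda q)}$, it suffices to treat $\rho=1/4$. Write $h=h^0-\gamma\log|\cdot|$ in $\D$, and let $U$ be the $(1/256)$-neighborhood of the annulus $A=\{1/8<|z|<3/4\}$. All the balls below lie in $\{1/16<|z|<1\}$, where $\mu\asymp\mu^\gamma_{h^0}$.

\step{Step 1: integrating against a chaos of negative parameter.}
Let $\alpha:=-\gamma\lambda\in(-2,0)$ and $\nu:=\mu^\alpha_{h^0}$. Inserting the factor $\nu(B(z,s))/\nu(B(z,s))$ in~\eqref{eq-V} and using Fubini's theorem, we get
\begin{equation}\label{eq-VO}
V_{1/4}(x)=4^4x^\lambda\int_U\mathcal O(w)\,\nu(dw),\qquad
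\mathcal O(w):=\sum_sx^{-\lambda}s^2\int_{A\cap B(w,s)}\frac{N_x(z,s)}{\nu(B(z,s))}\,dz .
\end{equation}
Let $\E_w$ denote expectation when $h^0$ is replaced by $g:=h^0-\alpha\log|\cdot-w|$. We claim that, uniformly in $x>0$ and $w\in U$,
\begin{equation}\label{eq-O}
\E_w\big[\mathcal O(w)^{3/2}\big]\preceq1 .
\end{equation}

\step{Step 2: proof of~\eqref{eq-O}.}
Put
\[
W_s:=\gamma\big(g_{4s}(w)+Q\log s\big)-\log x,\qquad \wh g:=\big(g(w+4s\,\cdot)-g_{4s}(w)\big)\big|_\D .
\]
As $s$ decreases through the dyadic numbers, $W_s$ is a Gaussian random walk with negative drift. By~\eqref{eq-zoom}, $\wh g$ is independent of $W_s$ and has the law of $(h^0-\alpha\log|\cdot|)|_\D$. The first identity in~\eqref{eq-lambda} says that $2+\alpha^2/2+\lambda\gamma Q=4$. So for $E\subset\D$,
\begin{equation}\label{eq-two-measures}
\mu(w+4sE)\asymp xe^{W_s}\mu^\gamma_{\wh g}(E),\qquad
\nu(w+4sE)\asymp s^4x^{-\lambda}e^{-\lambda W_s}\mu^\alpha_{\wh g}(E).
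\end{equation}

Let $M$ be twice the random variable in (M5) for the curve $(\eta-w)/(4s)$. Let $m$ be the infimum of the $\mu^\gamma_{\wh g}$-masses of the balls of radius $1/M$ in $B(0,3/4)$. Let $m'$ be the infimum of the $\mu^\alpha_{\wh g}$-masses of the balls of radius $1/4$ in $B(0,1/2)$. Each ball of radius $1/M$ in $B(0,3/4)$ contains one of $O(M^2)$ grid balls whose radius and distance from $0$ are at least a constant times $1/M$. Since $M$ is independent of the field, (M5) and the negative moment bounds of Section~\ref{sec-lqg} show that $1/m$ has finite moments of all orders. The same holds for $1/m'$.

For $z\in B(w,s)$, each interval counted by $N_x(z,s)$ contains a subinterval whose image lies in $\overline{B(z,2s)}$ and has diameter at least $s$. These images contain disjoint balls of radius $4s/M$. Hence $N_x(z,s)\preceq M^2$, and by~\eqref{eq-two-measures}, $N_x(z,s)=0$ unless $e^{W_s}m\preceq1$. The term of $\mathcal O(w)$ with index $s$ is therefore at most a constant times $\psi_s\Xi_s$, where
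\[
\psi_s:=e^{\lambda W_s}\min\{1,e^{-2W_s}\},\qquad\Xi_s:=M^2(1+m^{-2})/m' .
\]
The variable $\Xi_s$ is independent of $W_s$, and its moments are bounded uniformly in $s$.

The function $y\mapsto e^{\lambda y}\min\{1,e^{-2y}\}$ is bounded and integrable. By~\eqref{eq-green} and the Markov property, the sum $\Sigma:=\sum_s\psi_s$ satisfies $\E_w[\Sigma]\preceq1$ and $\E_w[\Sigma^2]\preceq1$, uniformly in $x$. By Jensen's inequality,
\[
\Big(\sum_s\psi_s\Xi_s\Big)^{3/2}\le\Sigma^{1/2}\sum_s\psi_s\Xi_s^{3/2}\le\Sigma^2+\sum_s\psi_s\Xi_s^3 .
\]
Taking expectations proves~\eqref{eq-O}.

\step{Step 3: conclusion.}
By~\eqref{eq-rooted} and~\eqref{eq-O}, $\E\int_U\mathcal O^{3/2}\,d\nu\preceq1$. For $1<q<3/2$, Jensen's and H\"older's inequalities give
\[
\E\Big[\Big(\int_U\mathcal O\,d\nu\Big)^q\Big]\le\E\int_U\nu(U)^{q-1}\mathcal O^q\,d\nu
\preceq\E\Big[\nu(U)^{1+\frac{q-1}{1-2q/3}}\Big]^{1-2q/3}.
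\]
Since $4/\alpha^2>1$, the right side is finite when $q$ is close to $1$. We conclude by~\eqref{eq-VO}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-moment}}

Fix $q>1$ as in Lemma~\ref{lem-V}, so close to $1$ that $\theta:=\lambda q$ satisfies $\theta<1$ and $\xi(\theta)<2$. This is possible by~\eqref{eq-lambda}. Write $\omega(x):=\min\{x,1/x\}^2$.

\step{Step 1: comparison with $V_\rho$.}
Assign each $k$ to a pair $(i,j)$, where $z_i$ is a marked point closest to $\eta(I_k)$ and $z_j$ is a marked point farthest from $z_i$. Then $r/2\le|z_i-z_j|\le r$. Fix $(i,j)$ and an integer $n_0$, and let $\Sigma$ be the sum of $\Delta_k^2$ over those $k$ with $|k|\le n_0$ which are assigned to $(i,j)$. It suffices to show that $\E[\Sigma^q]\preceq\ep^\theta$ uniformly in $n_0$.

The variable $\Sigma$ is bounded and is invariant under affine maps of $\C$. By (M1), its law is unchanged if the same increasing affine map is applied to the marked times and to the intervals $I_k$. For $a>0$ and $\beta\in[1,2]$, choose this map so that $t_i$ goes to $0$ and $t_j$ goes to $\pm a\beta$. Then $z_i=0$, and the cells have mass at most $c_0a\ep$, where $c_0=2/|t_i-t_j|$. As $a\to0$, with probability tending to $1$ uniformly in $\beta$, the marked points and the cells with $|k|\le n_0$ all lie in $B(0,1/16)$. We claim that on this event
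\begin{equation}\label{eq-charge}
\Sigma\preceq\sum_{\text{dyadic }\rho\le1/8}\omega(\rho/|z_j|)\,V_\rho(c_0a\ep).
\end{equation}

Indeed, let $k$ be assigned to $(i,j)$. The $k$th cell is connected, and it contains a point of modulus $\delta_k\le\rho_k$ and a point of modulus at least $\max\{\delta_k,d_k/2\}\ge\rho_k/2$. So it contains a point $y$ with $\rho_k/2\le|y|\le\rho_k$. Choose dyadic numbers $\rho,s$ with $\rho\le|y|<2\rho$ and $s_k/512<s\le s_k/256$. Then $\rho\asymp\rho_k$ and $s\le\rho/64$. For every $z\in B(y,s)$ we have $\rho/2<|z|<3\rho$, and the cell meets both $\overline{B(z,s)}$ and $\partial B(z,2s)$. It therefore contributes at least $\pi(s/\rho)^4\asymp(s_k/\rho_k)^4$ to $V_\rho(c_0a\ep)$. The contributions of different cells add up, so~\eqref{eq-charge} follows from~\eqref{eq-Delta}.

\step{Step 2: averaging over the marked time.}
For dyadic $\rho'$ let $A_{\rho'}:=\{\rho'\le|z|<2\rho'\}$. As $\eta$ is parameterized by mass, the set of $\beta\in[1,2]$ with $\eta(\pm a\beta)\in A_{\rho'}$ has measure at most $\min\{1,\mu(A_{\rho'})/a\}$. The weights in~\eqref{eq-charge} have a bounded sum. We can thus apply Jensen's inequality, integrate over $\beta$, and let $a\to0$ to get
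\begin{equation}\label{eq-pairs}
\E[\Sigma^q]\preceq\sup_{a>0}\sum_{\text{dyadic }\rho,\rho'\le1/8}\omega(\rho/\rho')\,\Upsilon_{\rho,\rho'}(a),
\end{equation}
where
\[
\Upsilon_{\rho,\rho'}(a):=\E\Big[\min\Big\{1,\frac{\mu(A_{\rho'})}a\Big\}V_\rho(c_0a\ep)^q\Big].
\]
Each pair in~\eqref{eq-pairs} can be written as $(2^{-n}\rho,2^{-n}\rho')$ with $n\ge1$ and $\max\{\rho,\rho'\}=1/4$. By~\eqref{eq-zoom},
\[
\Upsilon_{2^{-n}\rho,2^{-n}\rho'}(a)=\E\big[\Upsilon_{\rho,\rho'}(ae^{-S_{n\log2}})\big].
\]
Summing over $n$ with~\eqref{eq-green} gives
\begin{equation}\label{eq-integral}
\E[\Sigma^q]\preceq\sum_{\max\{\rho,\rho'\}=1/4}\omega(\rho/\rho')\int_0^\infty\Upsilon_{\rho,\rho'}(a)\,\frac{da}a .
\end{equation}

\step{Step 3: conclusion.}
For $w\in\D$ we have $-\gamma\log|\cdot-w|\ge-\gamma\log2$ on $\D$. So~\eqref{eq-rooted} and the monotonicity of $V_\rho$ in the measure yield
\[
\E\big[\mu(A_{\rho'})V_\rho(x)^q\big]\le\E\big[V_\rho(2^{\gamma^2}x)^q\big]\int_{A_{\rho'}}|w|^{-\gamma^2}\,dw .
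\]
By Lemma~\ref{lem-V},
\[
\Upsilon_{\rho,\rho'}(a)\preceq(a\ep)^\theta\rho^{-\xi(\theta)}\min\big\{1,(\rho')^{2-\gamma^2}/a\big\}.
\]
Since $0<\theta<1$, the integral in~\eqref{eq-integral} is at most a constant times $\ep^\theta\rho^{-\xi(\theta)}(\rho')^{\theta(2-\gamma^2)}$. Therefore
\[
\E[\Sigma^q]\preceq\ep^\theta\sum_{\text{dyadic }\rho\le1/4}\Big(\rho^{2-\xi(\theta)}+\rho^{2+\theta(2-\gamma^2)}\Big)\preceq\ep^\theta ,
\]
because both exponents are positive. \qed

\section{Non-degeneracy of the swapping map}\label{sec-dipole}

Lemma~\ref{lem-influence} can only be sharp if the leading coefficient in~\eqref{eq-laurent} is sometimes non-zero. In this section we show that this is so. By (M1), the statement does not depend on the choice of interval.

\begin{prop}\label{prop-dipole}
When an interval is resampled, $\PP[b_1\ne0]>0$.
\end{prop}

We first show that some coefficient is non-zero, and then that the first one is.

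\subsection{The swapping map is not the identity}

\begin{lem}\label{lem-not-id}
When an interval is resampled, with positive probability $f|_{\C\setminus K}$ is not the identity.
\end{lem}

\begin{proof}
Suppose that $f|_{\C\setminus K}$ is a.s.\ the identity for one interval, and hence for every interval. The same is then true in any coupling of two copies of $Z$, on the event that they match across $I$. To see this, compare both of them with a third copy obtained by resampling $I$ using independent randomness.

\step{Case 1: $\kappa\ge8$.}
For $y>0$, the last time before $0$ and the first time after $0$ at which $L=-y$ are linked. Let $P(y)$ be their common image under $\eta$, so that $P$ parameterizes the left boundary of $\eta((-\infty,0])$. The ratio $\Theta_y:=P(y)/P(1)$ is a measurable function of $Z$.

Let $Z'$ be obtained by resampling $I=[0,1]$. In the present case $K=\eta(I)$, so $\eta(t)\notin K$ for all rational $t<0$. Our assumption gives $\eta'=\eta$ on $(-\infty,0]$. Hence, for every $c>0$, a.s.
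\begin{equation}\label{eq-theta}
\Theta_y(c^{-1}Z_{c^2\cdot})=\Theta_y(c^{-1}Z'_{c^2\cdot}).
\end{equation}

The vector $Y(I)$ has a density on $\R^4$, as one sees by making Cameron--Martin shifts of each of $L$ and $R$ before and after its minimum. With probability tending to $1$ as $\delta\to0$,
\[
Y(I)=Y([\delta,1])+(L_\delta,L_\delta,R_\delta,R_\delta).
\]
Here $Y([\delta,1])$ is independent of $Z|_{[0,\delta]}$ and has the law of $\sqrt{1-\delta}\,Y(I)$. Translations and dilations act continuously on $L^1(\R^4)$, so $Z|_{[0,\delta]}$ and $Y(I)$ are asymptotically independent in total variation. It follows that $Z|_{(-\infty,0]}$, $Z|_{[0,\delta]}$, and $Z'|_{[0,\delta]}$ are asymptotically independent in total variation.

Approximate $\Theta_y$ in probability by functions of the restriction of $Z$ to a compact interval, and let $c\to0$ in~\eqref{eq-theta}. We find that $\Theta_y$ is a.s.\ unchanged when $Z|_{[0,\infty)}$ is replaced by an independent copy. So $\Theta_y$ is determined by $Z|_{(-\infty,0]}$. The same argument with $I=[-1,0]$ shows that it is determined by $Z|_{[0,\infty)}$. Therefore $\Theta_y$ is deterministic.

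By scaling, $\Theta_{yy'}=\Theta_y\Theta_{y'}$, so by continuity $\Theta_y=y^\zeta$ for some $\zeta\in\C$. Thus $P$ is a smooth curve. This is impossible, since it is an SLE$_{\gamma^2}(2-\gamma^2)$.

\step{Case 2: $\kappa\in(4,8)$.}
A chordal SLE$_\kappa$ in the upper half-plane a.s.\ cuts out a Jordan domain whose closure lies in the open half-plane. This follows from SLE duality. Indeed, when the point $1$ is swallowed, the outer boundary of the hull is a simple crosscut~\cite{Dub,Zha}. The left outer boundary of the remainder of the curve is a simple curve which bounces off this crosscut~\cite[Theorem 1.4]{IG1}, and the pockets between the two are such domains.

By (M6), we can therefore choose rational $0<t<T$ so that, with positive probability, the maximal cone interval $[\sigma,\sigma']$ in $[0,T]$ containing $t$ is mapped by $\eta$ to the closure of a Jordan domain $D$.

Move the marked point of the quantum disk $\eta([\sigma,\sigma'])$ along its boundary by an independent uniform fraction $\vartheta$ of the perimeter. By (M6), this preserves the conditional law of the marked disk. Sample a new path on $[\sigma,\sigma']$ from the conditional law of $Z|_{[\sigma,\sigma']}$ given the rest of $Z$ and the new marked disk. This produces a copy $Z'$ of $Z$ which agrees with $Z$ outside $(\sigma,\sigma')$. Both processes attain their coordinatewise minima over $[\sigma,\sigma']$ at $\sigma'$, so they match across every interval containing $[\sigma,\sigma']$.

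Apply our assumption to intervals with rational endpoints which decrease to $[\sigma,\sigma']$. When $D$ is a Jordan domain, the corresponding hulls decrease to $\overline D$. Hence $\eta'(s)=\eta(s)$ whenever $\eta(s)\notin\overline D$, and by continuity also at the limits of such times. In particular the two disks are embedded as the same domain $D$, with the same parameterization of $\partial D$ by LQG length from the marked point.

This means that the rotation of $\partial D$ by the fraction $\vartheta$ of its LQG length extends to a conformal automorphism of $D$. This holds for a.e.\ $\vartheta$, and so by continuity for all $\vartheta$. After uniformizing $D$, its boundary length measure is invariant under a compact group of M\"obius maps which acts transitively on the circle. Such a measure is absolutely continuous. This is a contradiction, because the LQG boundary measure is a.s.\ singular.
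\end{proof}

\subsection{Proof of Proposition~\ref{prop-dipole}}

By Lemma~\ref{lem-not-id}, there is a smallest $m\ge1$ with $\PP[b_m\ne0]>0$. Assume that $m\ge2$, so that $b_1=0$ a.s.\ for every resampling.

Let $f$ be the swapping map for a resampling of $I=[0,1]$. Fix a rational $t\notin I$ and put $w=\eta(t)$. For each large $n$, resample $[t,t+2^{-n}]$, using independent randomness for different $n$. Let $f_n$ be the swapping map, $b_m^{[n]}$ its $m$th coefficient, and $d_n$ the diameter of the cell. The sequence $|b^{[n]}_m|/d_n^{m+1}$ is stationary and ergodic, since Brownian scaling is mixing. Hence a.s.
\begin{equation}\label{eq-limsup}
\limsup_{n\to\infty}|b_m^{[n]}|/d_n^{m+1}>0 .
\end{equation}

The two resamplings commute. Let $\wt f_n$ be the swapping map for $[t,t+2^{-n}]$ after $I$ has been resampled, and let $g_n$ be the swapping map for $I$ after $[t,t+2^{-n}]$ has been resampled. Work on the event $\{w\notin K\}$. Choose $s>0$ with $\overline{B(w,3s)}\cap K=\emptyset$, and let $\Gamma=\partial B(w,s)$. For large $n$, the map $g_n$ is holomorphic on $B(w,2s)$ and
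\[
\wt f_n\circ f=g_n\circ f_n\qquad\text{near }\Gamma .
\]
By~\eqref{eq-distort}, $f_n$ and $\wt f_n$ tend to the identity away from $w$ and $f(w)$, respectively. So $g_n\to f$ uniformly near $\Gamma$, and also inside $\Gamma$ by the maximum principle.

The first Laurent coefficient of $\wt f_n$ vanishes a.s., since $\wt f_n$ is itself the swapping map of a resampling. Therefore
\[
0=\frac1{2\pi i}\oint_{f(\Gamma)}\wt f_n(\zeta)\,d\zeta=\frac1{2\pi i}\oint_\Gamma g_n(f_n(z))f'(z)\,dz .
\]
On $\Gamma$ we have $f_n(z)=z+b^{[n]}_m(z-w)^{-m}+O(d_n^{m+2})$, by~\eqref{eq-laurent} and the minimality of $m$. Expand $g_n$ to first order around $z$, and use $\oint_\Gamma g_nf'\,dz=0$. This gives
\[
0=b_m^{[n]}\left(\frac{((f')^2)^{(m-1)}(w)}{(m-1)!}+o(1)\right)+O(d_n^{m+2}).
\]
By~\eqref{eq-limsup}, the $(m-1)$st derivative of $(f')^2$ vanishes at $w$.

The points $\eta(t)\notin K$ with $t$ rational are dense in the connected open set $\C\setminus K$. So $(f')^2$ is a polynomial there. It tends to $1$ at $\infty$, and hence $f$ is a.s.\ the identity on $\C\setminus K$. This contradicts Lemma~\ref{lem-not-id}. \qed

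\section{The lower bound}\label{sec-lower}

We will construct a random vector $T$ with conditional mean zero given $\F_\ep$ whose second moment is at most of order $\ep^\lambda$ and whose covariance with $F$ is at least of order $\ep^\lambda$. The Cauchy--Schwarz inequality then bounds the conditional variance of $F$ from below.

\subsection{The test function}

For each $k$, take two conditionally independent copies, given $Y(I_k)$, of the increments of $Z$ on $I_k$, independently for different $k$. The first copies make up $Z$. If $G$ is a function of all these data, let $G^{(k)}$ be its value after the two copies for $I_k$ are exchanged. These exchanges commute, preserve the law, and fix $\F_\ep$.

Let $\iota_k>0$ be the largest radius of a ball contained in $\eta(I_k)$, and let $\ell_k:=\dist(w_k,\{z_0,z_1,z_2\})$. Fix a Lipschitz function $\phi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For a constant $M\ge100$, define
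\[
\chi_k:=\phi\Big(\frac{d_k}{M\iota_k}\Big)\,\phi\Big(\frac{M^3d_k}{r}\Big)\,\phi\Big(\frac{\ell_k}{Mr}\Big)\,\phi\Big(\frac r{M\ell_k}\Big).
\]
Thus $\chi_k>0$ only if the cell is round, small, and at distance comparable to $r$ from the marked points. Put
\[
G_k:=F-F^{(k)},\qquad H_k:=\chi_k\chi_k^{(k)}G_k .
\]
Then $H_k^{(k)}=-H_k$. By Lemma~\ref{lem-influence}, with constants depending on $M$,
\begin{equation}\label{eq-H}
|H_k|\le|G_k|\preceq\Delta_k\asymp(d_k/r)^2\qquad\text{on }\{\chi_k>0\}.
\end{equation}

\begin{prop}\label{prop-orth}
For each $M\ge100$, we have $\E\big[|\sum_{k\in\mathcal K}H_k|^2\big]\preceq\ep^\lambda$, uniformly over finite sets $\mathcal K\subset\Z$.
\end{prop}

\begin{prop}\label{prop-one}
There exist $M\ge100$ and a non-trivial compact interval $\mathcal J$ such that, for all small $\ep$ and all $k$ with $k\ep\in\mathcal J$,
\[
\E\big[\chi_k\chi_k^{(k)}|G_k|^2\big]\succeq\ep^{1+\lambda}.
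\]
\end{prop}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-main}, assuming Propositions~\ref{prop-orth} and~\ref{prop-one}]
Let $T:=\sum_{k\ep\in\mathcal J}H_k$ and $\overline F:=\E[F\mid\F_\ep]$. Exchanging the two copies for $I_k$ shows that $\E\langle F-\overline F,H_k\rangle=\frac12\E\langle G_k,H_k\rangle$. The sum defining $T$ has of order $1/\ep$ terms, so Proposition~\ref{prop-one} gives $\E\langle F-\overline F,T\rangle\succeq\ep^\lambda$. By Proposition~\ref{prop-orth} and the Cauchy--Schwarz inequality,
\[
\E\big[|F-\overline F|^2\big]\succeq\ep^\lambda.
\]

Let $X'$ be a conditionally independent copy of $X$ given $\F_\ep$. Then $\E[\dS(X,X')^2]\succeq\ep^\lambda$, while $\E[\dS(X,X')^{2q}]\preceq\ep^{\lambda q}$ by~\eqref{eq-upper}. Since $q>1$, the Paley--Zygmund inequality gives a constant $c>0$ with
\[
\PP\big[\dS(X,X')\ge2c\,\ep^{\lambda/2}\big]\ge2c .
\]
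On this event, any $X_\ep$ is at distance at least $c\,\ep^{\lambda/2}$ from $X$ or from $X'$. If $X_\ep$ is $\F_\ep$-measurable, these two alternatives have the same probability, which is therefore at least $c$.
\end{proof}

\subsection{Interaction of two cells}

In this subsection the implicit constants may depend on $M$. Write $D_{jk}:=|w_j-w_k|$.

\begin{lem}\label{lem-two}
Let $j\ne k$, and scale $\eta$ so that $r=1$. If $\chi_j\chi_k>0$ and $D_{jk}\ge100\max\{d_j,d_k\}$, then
\[
|H_k-H_k^{(j)}|\preceq d_j^2d_k^2/D_{jk}^2 .
\]
\end{lem}

\begin{proof}
Write $D=D_{jk}$. Both cells are at distance of order $1$ from each marked point, and so $D\preceq1$. Let $f_j,f_k$ be the two swapping maps. Let $\wt f_k$ be the swapping map for $I_k$ after the exchange at $j$, and define $\wt f_j$ symmetrically.

\step{Step 1: the cutoffs.}
By~\eqref{eq-distort}, $|f_j'-1|\le16d_j^2/D^2$ on $B(w_k,D/2)$. Hence the exchange at $j$ multiplies $d_k$ and $\iota_k$ by factors $1+O(d_j^2/D^2)$. It moves $w_k$ by $O(d_j^2/D)$ and the marked points by $O(d_j^2)$, so it multiplies $\ell_k$ and $r$ by such factors as well. Since $\phi(e^y)$ is Lipschitz in $y$, the exchange at $j$ changes $\chi_k$ by $O(d_j^2/D^2)$.

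After the exchange at $k$, the $j$th cell is $f_k(\eta(I_j))$. It has diameter $\asymp d_j$, is at distance $\asymp D$ from the new $k$th cell, and is at distance $\asymp1$ from the marked points. So the same reasoning shows that the exchange at $j$ changes $\chi_k^{(k)}$ by $O(d_j^2/D^2)$.

\step{Step 2: the second difference of the marked points.}
Let $\Gamma_j=\partial B(w_j,2d_j)$ and $\Gamma_k=\partial B(w_k,2d_k)$. On and outside these circles, making both exchanges moves points by the map $\wt f_k\circ f_j=\wt f_j\circ f_k$. The function
\[
e(z):=\wt f_k(f_j(z))-f_j(z)-f_k(z)+z
\]
is holomorphic there and vanishes at $\infty$. Thus
\[
e(z_i)=-\frac1{2\pi i}\left(\oint_{\Gamma_j}+\oint_{\Gamma_k}\right)\frac{e(\zeta)}{\zeta-z_i}\,d\zeta .
\]

Put $g(z):=\wt f_k(z)-z$, so that $e=g\circ f_j-(f_k-\mathrm{id})$. The functions $g$ and $f_k-\mathrm{id}$ are holomorphic on $B(w_j,5d_j)$. By Cauchy's theorem, we may therefore replace $e$ by $g\circ f_j-g$ in the integral over $\Gamma_j$. By~\eqref{eq-distort}, $|g'|\preceq d_k^2/D^2$ on $B(w_j,5d_j)$, and $|f_j(\zeta)-\zeta|\le d_j$ on $\Gamma_j$. The length of $\Gamma_j$ is $4\pi d_j$, so the integral over $\Gamma_j$ is $O(d_j^2d_k^2/D^2)$. Using the expression $\wt f_j\circ f_k$ instead gives the same bound for $\Gamma_k$. Hence $|e(z_i)|\preceq d_j^2d_k^2/D^2$.

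\step{Step 3: conclusion.}
The single exchanges move the marked points by $O(d_j^2)$ and $O(d_k^2)$, and $\Phi$ has bounded first and second derivatives on $\{|\mathbf z|\asymp1\}$. So
\[
|G_k-G_k^{(j)}|\preceq\max_i|e(z_i)|+d_j^2d_k^2\preceq d_j^2d_k^2/D^2 .
\]
The lemma follows from this, Step 1, and~\eqref{eq-H}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-orth}]
Let $j\ne k$, and let $a_{jk}$ be the average of $\langle H_j,H_k\rangle$ over the four configurations generated by the exchanges at $j$ and $k$. Then $\E\langle H_j,H_k\rangle=\E[a_{jk}]$. By the antisymmetry of $H_j$ and $H_k$, in each of the four configurations
\begin{equation}\label{eq-ajk}
a_{jk}=\tfrac14\big\langle H_j-H_j^{(k)},\ H_k-H_k^{(j)}\big\rangle .
\end{equation}
This is the identity behind the usual isometry for the divergence operator on the discrete cube.

Suppose $a_{jk}\ne0$, and consider one of the four configurations in which $|H_j||H_k|$ is largest. In this configuration $\chi_j\chi_k>0$, and $|a_{jk}|\le|H_j||H_k|\preceq d_j^2d_k^2/r^4$. If moreover $D_{jk}\ge100\max\{d_j,d_k\}$, then~\eqref{eq-ajk} and Lemma~\ref{lem-two} give $|a_{jk}|\preceq d_j^4d_k^4/(r^4D_{jk}^4)$. The four configurations have the same law, so
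\begin{equation}\label{eq-cov}
|\E\langle H_j,H_k\rangle|\preceq\E\left[\mathbf 1_{\{\chi_j\chi_k>0\}}\frac{d_j^2d_k^2}{r^4}\min\Big\{1,\frac{\max\{d_j,d_k\}^4}{D_{jk}^4}\Big\}\right].
\end{equation}

We charge each pair to its larger cell. If $\chi_j>0$, then $\eta(I_j)$ contains a ball of radius $d_j/(2M)$. These balls are disjoint, and the $j$th one lies within distance $d_j$ of $w_j$. Hence for each $k$,
\[
\sum_{j:\ \chi_j>0,\ d_j\le d_k}d_j^2\min\Big\{1,\frac{d_k^4}{D_{jk}^4}\Big\}\preceq\int_\C\min\Big\{1,\frac{d_k^4}{|z-w_k|^4}\Big\}\,dz\preceq d_k^2 .
\]
Summing~\eqref{eq-cov} over $j\ne k$, and using~\eqref{eq-H} for the diagonal terms, we obtain
\[
\E\Big[\Big|\sum_{k\in\mathcal K}H_k\Big|^2\Big]\preceq\E\Big[\sum_k\mathbf 1_{\{\chi_k>0\}}(d_k/r)^4\Big]\preceq\E\Big[\sum_k\Delta_k^2\Big]\preceq\ep^\lambda .
\]
The last inequality follows from Proposition~\ref{prop-moment}.
\end{proof}

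\subsection{Proof of Proposition~\ref{prop-one}}

The expectation is dominated by cells of atypically large Euclidean size. We produce such cells by an exponential tilt of the circle average process, as in the proof of the KPZ relation in~\cite{DS}. Lemma~\ref{lem-local} guarantees that the tilt does not affect the non-degeneracy of $b_1$.

Fix $u_*\notin\{t_0,t_1,t_2\}$. We will take $\mathcal J=[u_*,u_*+\delta]$ for a small constant $\delta>0$. By (M1) we may translate time by $k\ep$. The resampled interval is then $[0,\ep]$, we have $w_k=0$, and the marked points are $z_i=\eta(t_i-k\ep)$. We generate the resampled path from $Y([0,\ep])$ and an independent uniform variable, in a manner which commutes with Brownian scaling.

\step{Step 1: a local event.}
For $\ep_0>0$ and $n_0,M_0\ge1$, resample $[0,\ep_0]$ and let $J=[-n_0\ep_0,n_0\ep_0]$. Let $\mathcal A$ be the event that
\begin{itemize}
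\item $K\subset\inte\eta(J)$ and $\eta(J)\subset B(0,1/2)$;
\item $|b_1|\ge1/M_0$; and
\item the diameter of each of $\eta([0,\ep_0])$ and $\eta'([0,\ep_0])$ is at most $M_0$ times its inradius.
\end{itemize}
By Proposition~\ref{prop-dipole} and scale invariance, we can choose first $n_0$ large, then $\ep_0$ small, and then $M_0$ large, so that $p_0:=\PP[\mathcal A]>0$. On $\{\eta(J)\subset B(0,1/2)\}$, both $\eta|_J$ and $Z|_J$ are determined by $h|_\D$ and the unparameterized curve. By Lemma~\ref{lem-local}, $\mathcal A$ is a.s.\ determined by these two objects and the uniform variable.

For $\ep<\ep_0$, put $x:=\ep/\ep_0$, and let $\mathcal A_x$ be the event $\mathcal A$ for the pair $(h^x,\eta^x)$ of~\eqref{eq-rescale}. It has probability $p_0$ and is independent of $(S_t)_{t\le\tau_x}$. On $\mathcal A_x$, the resampling of $[0,\ep]$ for the original curve satisfies
\begin{equation}\label{eq-local}
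d_k\le e^{-\tau_x},\qquad|b_1|\ge e^{-2\tau_x}/M_0,\qquad d_k\le M_0\iota_k,\qquad d_k^{(k)}\le M_0\iota_k^{(k)} .
\end{equation}

\step{Step 2: the tilted measure.}
Let $y\in(0,1)$ be a small constant, and assume that $x<y$. By~\eqref{eq-lambda}, $\exp(-(1+\lambda)S_t-4t)$ is a martingale, and it is bounded up to time $\tau_x$. So
\begin{equation}\label{eq-tilt}
d\wt\PP:=(y/x)^{1+\lambda}e^{-4(\tau_x-\tau_y)}\,d\PP
\end{equation}
is a probability measure. By Step 1, $\wt\PP[\mathcal A_x]=p_0$.

By Girsanov's theorem, under $\wt\PP$ the process $S$ has an additional drift $-(1+\lambda)\gamma^2$ on $[\tau_y,\tau_x]$. Remove this drift by adding a non-negative radial function to $h$, and call the result $\wt h$. Let $\wt\eta$ be the curve $\eta$ parameterized by $\mu^\gamma_{\wt h}$-mass. Under $\wt\PP$, the pair $(\wt h,\wt\eta)$ has the original law of $(h,\eta)$.

We have $h\le\wt h$, with equality outside $B(0,e^{-\tau_y})$, and $\tau_y$ is the same for both fields. Hence for each $t$ there is a $t'$ with $\eta(t)=\wt\eta(t')$ and
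\[
|t-t'|\le\mu^\gamma_{\wt h}\big(B(0,e^{-\tau_y})\big).
\]
The $\wt\PP$-law of the right side is the $\PP$-law of $y\mu(\D)$, whatever the value of $x$.

The four points $0$ and $\wt\eta(t_i-u_*)$ are a.s.\ distinct, and $\wt\eta$ is continuous. We can therefore choose $M_1$ large and $\delta$ small so that the following holds for all sufficiently small $y$, all $x<y$, and all $k\ep\in\mathcal J$. With $\wt\PP$-probability at least $1-p_0/4$,
\begin{equation}\label{eq-macro}
\text{the mutual distances of $0,z_0,z_1,z_2$ lie in $[1/M_1,M_1]$.}
\end{equation}
Fix $M:=100M_0M_1^2$.

\step{Step 3: conclusion.}
Assume~\eqref{eq-local} and~\eqref{eq-macro}, and that $\tau_x\ge T_0$ for a large constant $T_0=T_0(M_0,M_1)$. Then $\chi_k=\chi_k^{(k)}=1$, by~\eqref{eq-move}. By~\eqref{eq-laurent}, the exchange at $k$ moves $z_i$ to $z_i+b_1/z_i+O(d_k^3)$. A direct computation gives
\[
\det\big(\mathbf z,\mathbf z^{(k)}\big)=b_1\frac{(z_1-z_0)(z_2-z_0)(z_2-z_1)}{z_0z_1z_2}+O(d_k^3).
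\]
By~\eqref{eq-chordal} and~\eqref{eq-local}, it follows that $|G_k|\succeq e^{-2\tau_x}$, provided that $T_0$ is large enough.

Now fix $y$ small enough for Step 2 and so that $\PP[\tau_y<T_0]\le p_0/8$. Then fix $T_1$ with $\PP[\tau_y>T_1]\le p_0/8$. The law of $\tau_y$ is the same under $\PP$ and $\wt\PP$, and $\tau_x\ge\tau_y$. So the intersection $\mathcal B$ of $\mathcal A_x$, the event~\eqref{eq-macro}, and $\{T_0\le\tau_y\le T_1\}$ satisfies $\wt\PP[\mathcal B]\ge p_0/2$. By~\eqref{eq-tilt}, for all $\ep<y\ep_0$,
\[
\E\big[\chi_k\chi_k^{(k)}|G_k|^2\big]\succeq\E\big[e^{-4\tau_x}\mathbf 1_{\mathcal B}\big]\ge e^{-4T_1}(x/y)^{1+\lambda}\,\wt\PP[\mathcal B]\succeq\ep^{1+\lambda}.
\]
This proves Proposition~\ref{prop-one} and completes the proof of Theorem~\ref{thm-main}. \qed

\end{document}
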